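\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Auh}{A\langle u,h\rangle}

\begin{document}

\title{Solving equations over $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every non-singular system of unitary equations with
coefficients in a unital $C^*$-algebra $A$ has a solution in a
$C^*$-algebra containing $A$, and that Brouwer's fixed point theorem
holds over $A$ in the same sense. The algebra $A$ need not have a trace
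or any finite dimensional approximations. For group $C^*$-algebras one
obtains the conjectures of Kervaire--Laudenbach and of Howie. The proof
takes place at the level of matrices, where a degree argument selects
a compression of $A$ and a solution of the compressed equations
simultaneously. As an application, we show that the properly infinite
$C^*$-algebra $\cO_2 * C([-1,1])$ has infinite real rank and that its
full elements are not dense.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
The irregular $C^*$-algebras of Villadsen, \cite{Vil}, and R\o rdam,
\cite{Ror}, owe their properties to a fact from topology: certain
sections must vanish somewhere. Regularity theorems often go the other
way and produce \emph{full} elements, which vanish in no quotient.
Thus Perera and R\o rdam, \cite{PR}, found a full $^*$-homomorphism
from $M_n$ into any separable unital $C^*$-algebra of real rank zero
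without representations of dimension less than $n$. They close by
recalling the corresponding question for general $C^*$-algebras, the
Global Glimm problem, and its origin in the theory of purely infinite
$C^*$-algebras. There it is what separates weak pure infiniteness from
pure infiniteness (\cite[Proposition~4.15]{KR}). That case was recently
settled for exact $C^*$-algebras in \cite{OAI}, where exactness serves
to perturb a given element so that it vanishes in no quotient.

One might hope that an infinite $C^*$-algebra always has room for such
a perturbation. An element $x$ is far from the full elements when each
equation $x=\theta$, with $\theta$ small, holds in some quotient, so an
obstruction would be a version of Brouwer's fixed point theorem. That
theorem fails in infinite dimensions (Kakutani, \cite{Kak}), even for
approximate fixed points of Lipschitz maps (Lin and Sternfeld,
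\cite{LS}). Nor does it seem meaningful to count equations against
unknowns: if $s_1,s_2$ are isometries with orthogonal ranges, then the
one equation $s_1x+s_2y=0$ says that both $x$ and $y$ are zero.

Our main result, Theorem~\ref{main}, is that the degree of a system of
equations nevertheless forces a solution over \emph{every} unital
$C^*$-algebra $A$. For example, if $a_0,\dots,a_l$ are unitaries in $A$
and $e_1,\dots,e_l$ are integers with non-zero sum, then the equation
\begin{equation}\label{word}
a_0\,u^{e_1}a_1\,u^{e_2}\cdots u^{e_l}a_l=1
\end{equation}
is solved by a unitary $u$ in some $C^*$-algebra containing $A$. The
same holds for systems with linearly independent exponent vectors, for
fixed point equations in self-adjoint contractions, and for any
combination of the two.

For $A=M_N$ the statement about unitaries is the theorem of
Gerstenhaber and Rothaus, \cite{GR}, which we shall use. Pestov,
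\cite{Pes}, observed that it passes to ultraproducts of unitary groups,
and hence to hyperlinear groups; see also Klyachko and Thom, \cite{KT}.
Such arguments require that the coefficients be approximated by
matrices, and they say nothing about an infinite $C^*$-algebra. The
assertion that \eqref{word} can be solved over every group is the
Kervaire--Laudenbach conjecture, and the version for systems is due to
Howie, \cite{How}. Both follow from our theorem
(Corollary~\ref{groups}). We understand that proofs of these two
conjectures have been announced in the collection \cite{OAI2}. We have
not seen them, and claim no priority for the case of groups. The theorem
for $C^*$-algebras is, as far as we know, new, both for unitary equations
and for fixed points.

In Section~5 we return to full elements. They are dense in each exact,
unital, properly infinite $C^*$-algebra. By contrast, if one freely
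adjoins a self-adjoint contraction to any unital properly infinite
$C^*$-algebra, then the full elements are no longer dense and the real
rank is infinite (Theorem~\ref{full}). So proper infiniteness cannot
take the place of exactness in the perturbation argument. We do not
decide whether all weakly purely infinite $C^*$-algebras are purely
infinite.

The proof of the main theorem falls into two parts. In Section~3 we
compress the coefficients to an $N$-dimensional subspace of a Hilbert
space and solve the compressed equations. This is of use only if the
subspace contains, approximately, the images of a given vector under all
short monomials in the coefficients and in the solution. We therefore
treat the subspace as one more unknown. A frame for it satisfies a linear
equation which depends on finitely many scalar parameters. Where that
equation is close to singular we add an approximate null vector, placed in
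further copies of the representation. This makes the problem
finite dimensional and its solution set compact, so that it has a degree.

The second part, in Sections~2 and~4, is a routine passage from
approximate solutions along one vector to an exact solution, by way of
the GNS construction. The use of finite dimensional subspaces spanned by
short words applied to a vector is familiar from work on residual finite
dimensionality, see \cite{Choi} and \cite{CS}.

\section{Systems of equations}
\noindent
In this short section we say what is meant by solving a system of
equations, and we reduce the problem to one that involves a single vector.

Unital $C^*$-algebras are taken to be non-zero, and free products are full
and unital. Fix integers $n,k\ge 0$. For a unital $C^*$-algebra $A$, let
$\Auh$ be the universal $C^*$-algebra generated by a unital copy of $A$,
unitaries $u_1,\dots,u_n$, and self-adjoint contractions
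$h_1,\dots,h_k$. In other words, $\Auh$ is the free product of $A$ with
$n$ copies of $C(\mathbb T)$ and $k$ copies of $C([-1,1])$.

A \emph{unitary word} over $A$ is a finite product in $\Auh$, with a given
factorization, in which each factor is one of the following: $u_j$ or
$u_j^{-1}$ for some $j$; a unitary in $A$; or $e^{ib}$ for a self-adjoint
element $b$ in $\Auh$. Its \emph{exponent vector} is the element of
$\mathbb Z^n$ whose $j$th entry is the number of factors $u_j$ minus the
number of factors $u_j^{-1}$.

\begin{definition}\label{system}
A \emph{non-singular system} over $A$ is a system of equations
\begin{equation}\label{eqs}
w_1=\dots=w_r=1,\qquad h_1=\theta_1,\ \dots,\ h_k=\theta_k,
\end{equation}
where $w_1,\dots,w_r$ are unitary words whose exponent vectors are
linearly independent over $\mathbb Q$, and $\theta_1,\dots,\theta_k$ are
arbitrary self-adjoint contractions in $\Auh$. The system is
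\emph{solvable over $A$} if there is a unital $^*$-homomorphism $\pi$ from
$\Auh$ to some $C^*$-algebra, injective on $A$, such that $\pi(w_i)=1$ and
$\pi(h_j)=\pi(\theta_j)$ for all $i$ and $j$.
\end{definition}

\noindent
One must be prepared to enlarge $A$, since the generator of
$C(\mathbb T)$ has no square root in $C(\mathbb T)$. We write $D$ for the
finite set consisting of the elements $w_i-1$ and $h_j-\theta_j$.

\begin{lem}\label{vector}
Suppose that for each state $\varphi$ on $A$, each finite subset $S$ of
$\Auh$, and each $\varepsilon>0$, there are a unital representation $\pi$
of $\Auh$ and a unit vector $\xi$ such that
\[
\langle\pi(a)\xi,\xi\rangle=\varphi(a),\qquad
\|\pi(dx)\xi\|<\varepsilon,\qquad a\in A,\ d\in D,\ x\in S.
\]
Then \eqref{eqs} is solvable over $A$.
\end{lem}

\begin{proof}
Fix $\varphi$. The vector states in the hypothesis form a net indexed by
$(S,\varepsilon)$. Any weak$^*$ cluster point $\psi$ is a state on $\Auh$
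that extends $\varphi$ and satisfies $\psi(x^*d^*dx)=0$ for all $x$ in
$\Auh$ and $d$ in $D$. The GNS representation of $\psi$ therefore
annihilates $D$. The direct sum of these representations over all
$\varphi$ is faithful on $A$.
\end{proof}

\section{Matrix solutions on a moving subspace}
\noindent
Let $S_N$ be the real vector space of self-adjoint $N\times N$ matrices.
Fix $m\ge1$ and put
\[
P_N=S_N^m\times U(N)^n\times S_N^k .
\]
A point of $P_N$ is written $p=(C,U,X)$. The group $G=U(N)$ acts on
tuples of matrices by conjugation, $p\mapsto gpg^*$. A \emph{monomial} is
a finite string $v$, possibly empty, in the letters
\[
c_1,\dots,c_m,\quad u_1^{\pm1},\dots,u_n^{\pm1},\quad h_1,\dots,h_k.
\]
Substituting $C_i$, $U_j$, $X_j$ for $c_i$, $u_j$, $h_j$ gives a matrix
$v(p)$, and $v(gpg^*)=gv(p)g^*$.

The following data are fixed throughout this section.
\begin{enumerate}\itemsep=1mm
\item[(a)] An infinite dimensional Hilbert space $H$, a unit vector $\xi$
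in $H$, and self-adjoint contractions $a_1,\dots,a_m$ on $H$.
\item[(b)] A finite set $\cV$ of monomials and a number $\delta>0$. We put
$N=1+m|\cV|$.
\item[(c)] Continuous $G$-equivariant maps $W\colon P_N\to U(N)^n$ and
$\Theta\colon P_N\to S_N^k$ with $\|\Theta_j(p)\|\le1$ for all $j$ and $p$.
\end{enumerate}
Let $\deg W$ denote the degree of the self-map $U\mapsto W(0,U,0)$ of
$U(N)^n$; it is $1$ if $n=0$. Let $H^\infty$ be the direct sum of
countably many copies of $H$, and put $K=H\oplus H^\infty$. The operators
$a_i$ act diagonally on these spaces, and $H$ is identified with the first
summand of $K$.

We shall use the degree of a section of a vector bundle (see for example
\cite[Chapter~5]{Hir}). Let $E$ be an oriented real vector bundle over an
oriented manifold $Q$, with rank equal to $\dim Q$. A continuous section
$s$ that is defined on an open subset of $Q$ and has compact zero set has
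a degree, namely its intersection number with the zero section. The degree
is $0$ if $s$ has no zeros, it depends only on the restriction of $s$ to a
neighbourhood of the zero set, and in a trivialization it is the Brouwer
degree at $0$. If $s$ is a section of the pull-back of $E$ over a
relatively open subset of $[0,1]\times Q$, and $s$ has compact zero set,
then its restrictions at $t=0$ and $t=1$ have the same degree.

We begin with the linear equation for the frame. Index the standard basis
$(e_\iota)$ of $\C^N$ by the set
\[
I=\{0\}\cup\big(\{1,\dots,m\}\times\cV\big),
\]
and write $y_\iota=Ye_\iota$ for the columns of a matrix $Y$ in $M_N$. For
$H'=H$, $H^\infty$ or $K$, let $\cL(H')$ be the Hilbert space of linear
maps $\C^N\to H'$ with the Hilbert--Schmidt norm $\|\cdot\|_2$. For
\[
\omega=(t,Y,p)\in[0,1]\times M_N\times P_N
\]
define a bounded operator $L_\omega$ on $\cL(H')$ by
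\begin{equation}\label{L}
(L_\omega T)e_0=Ty_0,\qquad
(L_\omega T)e_{(i,v)}=Ty_{(i,v)}-t\,a_iT\,v(p)y_0 .
\end{equation}
It depends norm continuously on $\omega$. Choose an orthonormal family
$(\xi_\iota)_{\iota\in I}$ in $H$ with $\xi_0=\xi$, and define $b_t$ in
$\cL(H)$ by
\[
b_te_0=\xi,\qquad b_te_\iota=(1-t)\xi_\iota\quad(\iota\ne0).
\]
At $t=1$ the equation $L_\omega T=b_t$ implies that $Ty_0=\xi$, and that
each $a_i$ maps each of the vectors $Tv(p)y_0$ into the range of $T$. At
$t=0$ it reads $TY=b_0$.

Let $G$ act by $g\cdot(t,Y,p)=(t,gY,gpg^*)$. Then
\begin{equation}\label{cov}
L_{g\omega}(Tg^*)=L_\omega T .
\end{equation}
Let $\Omega$ be the set of those $\omega$ for which $L_\omega$ is
invertible on $\cL(H)$, and put $\mu(\omega)=\|L_\omega^{-1}\|$ for
$\omega$ in $\Omega$. The set $\Omega$ is relatively open, the function
$\mu$ is continuous, and both are $G$-invariant by \eqref{cov}.

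Let $M$ be the set of pairs $(Y,p)$ in $M_N\times P_N$ for which the
vectors $y_\iota$ ($\iota\in I$) and $v(p)y_0$ ($v\in\cV$) together span
$\C^N$. It is open and invariant. An element of $G$ that fixes $(Y,p)$
fixes all these vectors, so $G$ acts freely on $M$. Hence $Q=M/G$ is a
manifold and $M\to Q$ is a principal $G$-bundle.

\begin{lem}\label{omega}
The set $\Omega$ is contained in $[0,1]\times M$. For each real number
$\alpha$, the set $\{\omega\in\Omega\mid\mu(\omega)\le\alpha\}$ is closed
in $[0,1]\times M_N\times P_N$.
\end{lem}

\begin{proof}
If $(Y,p)\notin M$, then some non-zero $T$ in $\cL(H)$ vanishes on all the
vectors $y_\iota$ and $v(p)y_0$, and so $L_\omega T=0$. The second claim
holds because a norm limit of invertible operators, whose inverses have
norm at most $\alpha$, is again an operator of this kind.
\end{proof}

\noindent
The exact solution $L_\omega^{-1}b_t$ may stay bounded as $\omega$
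approaches the boundary of $\Omega$. We now replace it by an approximate
solution that does not.

\begin{lem}\label{frame}
There is a continuous map $J\colon\Omega\to\cL(K)$ such that, for all
$\omega=(t,Y,p)$ in $\Omega$ and $g$ in $G$:
\begin{enumerate}\itemsep=1mm
\item[(i)] $J(g\omega)=J(\omega)g^*$;
\item[(ii)] $\|L_\omega J(\omega)-b_t\|_2\le\delta$;
\item[(iii)] $\|J(\omega)\|_2\ge\frac{\delta}{2}(\mu(\omega)-2)$;
\item[(iv)] the component of $J(\omega)$ in $\cL(H)$ is
$L_\omega^{-1}b_t$, and its component in $\cL(H^\infty)$ is zero when
$\mu(\omega)\le2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega_0\in\Omega$. By the definition of $\mu$ there is $T_0$ in
$\cL(H)$ with $\|T_0\|_2=1$ such that the inequality
$\|L_\omega T_0\|_2<2/\mu(\omega)$ holds at $\omega=\omega_0$, and hence
near $\omega_0$. By Lemma~\ref{omega}, $\Omega\to\Omega/G$ is a principal
$G$-bundle. Take a continuous local section $\sigma\colon O\to\Omega$
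through $\omega_0$ on whose image the inequality holds, and put
\[
T_O(g\sigma(x))=T_0g^*,\qquad g\in G,\ x\in O.
\]
This defines a continuous map on the preimage of $O$, and by \eqref{cov}
it satisfies
\begin{equation}\label{null}
T_O(g\omega)=T_O(\omega)g^*,\qquad \|T_O(\omega)\|_2=1,\qquad
\|L_\omega T_O(\omega)\|_2\le 2/\mu(\omega).
\end{equation}
The space $\Omega/G$ is open in $[0,1]\times Q$. It therefore has a
countable, locally finite partition of unity $(f_l)$ with each $f_l$
supported in one such set $O_l$. Regard $f_l$ as a function on $\Omega$
and put
\[
T(\omega)=\bigoplus_l f_l(\omega)^{1/2}\,T_{O_l}(\omega)\in\cL(H^\infty).
\]
Then $T$ is continuous. As $L_\omega$ acts on each summand separately, $T$
has the three properties in \eqref{null} on all of $\Omega$. The map
\[
J(\omega)=L_\omega^{-1}b_t\ \oplus\
\tfrac{\delta}{2}\max\{\mu(\omega)-2,0\}\,T(\omega)
\]
satisfies (i)--(iv).
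\end{proof}

\noindent
Fix such a map $J$. It remains to choose the parameters so that $J$ is an
isometry, $C_i$ is the compression of $a_i$, and the matrix equations hold.
For a unitary matrix $V$ without eigenvalue $-1$, let
$\lambda(V)=-i\log V\in S_N$, where $\log$ is the principal branch. Let
$\Omega'$ be the open invariant subset of $\Omega$ on which no $W_j(p)$ has
eigenvalue $-1$. Define $F\colon\Omega'\to S_N^{1+m+n+k}$ by
\begin{equation}\label{F}
F(\omega)=\Big(J^*J-1,\ \big(C_i-J^*a_iJ\big)_i,\
\big(\lambda(W_j(p))\big)_j,\ X-\Theta(p)\Big),
\end{equation}
where $J=J(\omega)$. This map is continuous, and
$F(g\omega)=gF(\omega)g^*$.

\begin{lem}\label{compact}
The zero set of $F$ is compact.
\end{lem}

\begin{proof}
Suppose that $F(\omega)=0$. Then $J$ is an isometry, and the matrices $C_i$
and $X_j$ are contractions. Hence so is each $v(p)$. By \eqref{L} and
Lemma~\ref{frame}~(ii),
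\[
\|y_0\|=\|Jy_0\|\le1+\delta,\qquad
\|y_{(i,v)}\|=\|Jy_{(i,v)}\|\le\|y_0\|+1+\delta .
\]
The zero set is thus contained in a compact subset of
$[0,1]\times M_N\times P_N$.

Since $\|J\|_2=\sqrt N$, Lemma~\ref{frame}~(iii) gives
$\mu(\omega)\le2+2\sqrt N/\delta$. By Lemma~\ref{omega}, any limit of zeros
of $F$ belongs to $\Omega$. All the matrices $W_j(p)$ equal $1$ at such a
limit, so it belongs to $\Omega'$, and it is a zero of $F$ by continuity.
\end{proof}

\noindent
Consider the vector bundle $E=M\times_G S_N^{1+m+n+k}$ over $Q$. Its rank
equals the dimension of $Q$, because
\[
\dim Q=2N^2+(m+n+k)N^2-N^2=(1+m+n+k)N^2 .
\]
As $M$ is orientable and $G$ is connected, both $Q$ and $E$ are orientable;
we fix orientations. The equivariant map $F$ defines a section of the
pull-back of $E$ over the open subset $\Omega'/G$ of $[0,1]\times Q$. Denote
its restriction at time $t$ by $F_t$.

\begin{lem}\label{start}
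The degree of $F_0$ is $\pm\deg W$.
\end{lem}

\begin{proof}
At $t=0$ we have $L_\omega T=TY$. So $\omega$ belongs to $\Omega$ precisely
when $Y$ is invertible, in which case $\mu(\omega)=\|Y^{-1}\|$ and
$L_\omega^{-1}b_0=b_0Y^{-1}$. By polar decomposition, each orbit of such
points contains exactly one point at which $Y$ lies in the cone $S_N^{++}$
of positive invertible matrices. This identifies the corresponding open
subset of $Q$ with the connected manifold $S_N^{++}\times P_N$, and it
trivializes $E$ there. Up to sign, the degree of $F_0$ is therefore the
Brouwer degree of \eqref{F} restricted to $t=0$ and $Y\in S_N^{++}$.

The map $b_0$ is an isometry, so $J^*J\ge Y^{-2}$ by
Lemma~\ref{frame}~(iv). Hence $\|Y^{-1}\|\le1$ at every zero, and we may
restrict to the open set where $\|Y^{-1}\|<2$. On that set $J=b_0Y^{-1}$.
For $0\le s\le1$ consider the map
\[
\Big(Y^{-2}-1,\ \big(C_i-sY^{-1}b_0^*a_ib_0Y^{-1}\big)_i,\
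\big(\lambda(W_j(sC,U,sX))\big)_j,\ X-s\Theta(p)\Big),
\]
defined where no $W_j(sC,U,sX)$ has eigenvalue $-1$. The zeros of this
homotopy are given by
\[
Y=1,\qquad C_i=s\,b_0^*a_ib_0,\qquad W_j(sC,U,sX)=1,\qquad X=s\Theta(p),
\]
and they form a compact set. At $s=1$ we have $F_0$. At $s=0$ we have the
product of the map $Y\mapsto Y^{-2}-1$, the identity maps in $C$ and $X$, and
the map $U\mapsto(\lambda(W_j(0,U,0)))_j$. The first of these is a
diffeomorphism onto a neighbourhood of $0$, and the last has degree
$\pm\deg W$.
\end{proof}

\noindent
We can now prove the result that this section was aiming at.

\begin{thm}\label{model}
Given the data {\rm(a)--(c)}, suppose that $\deg W\ne0$. Then there are an
isometry $J\colon\C^N\to K$, a point $p=(C,U,X)$ in $P_N$, and a vector $y$
in $\C^N$ such that:
\begin{enumerate}\itemsep=1mm
\item[(i)] $W(p)=(1,\dots,1)$, $X=\Theta(p)$, and $C_i=J^*a_iJ$ for all $i$;
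\item[(ii)] $\|Jy-\xi\|\le\delta$;
\item[(iii)] $\|a_iJv(p)y-JC_iv(p)y\|\le\delta$ for all $i$ and all $v$ in
$\cV$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{compact} the sections $F_0$ and $F_1$ have the same degree,
and it is non-zero by Lemma~\ref{start}. So $F$ has a zero
$\omega=(1,Y,p)$. Put $J=J(\omega)$ and $y=y_0$. Then $J$ is an isometry and
(i) holds. Lemma~\ref{frame}~(ii) gives (ii), and it also gives
\[
\|Jy_{(i,v)}-a_iJv(p)y\|\le\delta .
\]
The vector $a_iJv(p)y$ is thus within $\delta$ of the range of $J$. Its
orthogonal projection onto that range is $JJ^*a_iJv(p)y=JC_iv(p)y$, whence
(iii).
\end{proof}

\section{Applications to operator algebras and groups}

\begin{thm}\label{main}
Every non-singular system over a unital $C^*$-algebra $A$ is solvable
over $A$.
\end{thm}

\begin{proof}
We make two reductions. By adding equations of the form $u_j=1$ we can
assume that $r=n$, so that the exponent vectors form a square matrix $R$
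with $\det R\ne0$. Next, it is enough to solve the image of the system under
the natural map $\Auh\to A^{**}\langle u,h\rangle$. Each unitary in
$A^{**}$ is an exponential, so we can assume that each factor of each $w_i$
is of the form $u_j^{\pm1}$ or $e^{ib}$.

Let $\cF$ be the universal unital $C^*$-algebra generated by unitaries
$u_1,\dots,u_n$, self-adjoint contractions $h_1,\dots,h_k$, and one further
self-adjoint contraction $c_a$ for each self-adjoint contraction $a$ in $A$.
Let $q\colon\cF\to\Auh$ be the surjection given by $c_a\mapsto a$,
$u_j\mapsto u_j$, and $h_j\mapsto h_j$. Lift each $\theta_j$ to a
self-adjoint contraction $\widehat\theta_j$ in $\cF$. Lift each $w_i$ to a
unitary $\widehat w_i$ factor by factor, using a self-adjoint lift of $b$ for
a factor $e^{ib}$. This gives a lift $\widehat d$ of each $d$ in $D$.

We verify the hypothesis of Lemma~\ref{vector}. Let $\varphi$, $S$ and
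$\varepsilon$ be given. Let $A$ act on $H$ by an infinite multiple of the GNS
representation of $\varphi$, and let $\xi$ be a unit vector that induces
$\varphi$. Choose a lift $\widehat x$ of each $x$ in $S$, and choose linear
combinations $f_{d,x}$ of monomials in the generators of $\cF$ with
\begin{equation}\label{poly}
\|\widehat d\,\widehat x-f_{d,x}\|<\varepsilon/6,\qquad d\in D,\ x\in S.
\end{equation}
There are distinct self-adjoint contractions $a_1,\dots,a_m$ in $A$ and a
number $\ell\ge1$ such that all the monomials used have length at most
$\ell$, and involve no $c_a$ other than $c_i=c_{a_i}$. Let $\cV$ be the set
of all monomials of length less than $\ell$ in the letters $c_i$,
$u_j^{\pm1}$, $h_j$, and put $N=1+m|\cV|$.

Put $\kappa(s)=\max\{-1,\min\{s,1\}\}$ for real $s$. Each $p=(C,U,X)$ in
$P_N$ determines a unital $^*$-homomorphism $\sigma_p\colon\cF\to M_N$ by
\[
\sigma_p(c_i)=\kappa(C_i),\qquad \sigma_p(u_j)=U_j,\qquad
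\sigma_p(h_j)=\kappa(X_j),
\]
the remaining generators being sent to $0$. For each $f$ in $\cF$ the map
$p\mapsto\sigma_p(f)$ is continuous and equivariant. This is clear for
polynomials, and it follows in general by uniform approximation. Set
\[
W_i(p)=\sigma_p(\widehat w_i),\qquad
\Theta_j(p)=\sigma_p(\widehat\theta_j).
\]
Deforming each factor $e^{ib}$ to $1$ through $e^{isb}$, we see that
$U\mapsto W(0,U,0)$ is homotopic to the self-map of $U(N)^n$ given by $n$
words in the free group with exponent matrix $R$. By the theorem of
Gerstenhaber and Rothaus, \cite{GR}, such a map has degree $(\det R)^N$. (The
rational cohomology of $U(N)$ is an exterior algebra on $N$ primitive
classes, and the map acts by $R$ on the $n$ copies of each class.) Hence
$\deg W\ne0$.

Let $0<\delta\le1$, and take $J$, $p$ and $y$ from Theorem~\ref{model}. The
matrices $C_i$ and $X_j$ are contractions, so $\sigma_p(v)=v(p)$ for every
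monomial $v$, and $\sigma_p(\widehat d\,)=0$ for all $d$ in $D$. Extend the
diagonal representation of $A$ on $K$ to a representation $\pi$ of $\Auh$ by
\[
\pi(u_j)=JU_jJ^*+(1-JJ^*),\qquad \pi(h_j)=JX_jJ^* .
\]
We claim that each monomial $v$ of length $|v|\le\ell$ satisfies
\begin{equation}\label{track}
\|\pi(q(v))\xi-Jv(p)y\|\le(|v|+1)\delta .
\end{equation}
For the empty monomial this is Theorem~\ref{model}~(ii). Multiplying $v$ on
the left by $u_j^{\pm1}$ or $h_j$ does not increase the left-hand side, since
these letters act as contractions and
\[
\pi(u_j^{\pm1})J=JU_j^{\pm1},\qquad \pi(h_j)J=JX_j .
\]
If $|v|<\ell$, then multiplying $v$ on the left by $c_i$ increases the
left-hand side by at most $\delta$, by Theorem~\ref{model}~(iii). This proves
\eqref{track}.

The polynomials $f_{d,x}$ were chosen before $\delta$. For $\delta$ small
enough we therefore have
\[
\|\pi(q(f_{d,x}))\xi-J\sigma_p(f_{d,x})y\|<\varepsilon/2,\qquad
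d\in D,\ x\in S.
\]
Now $\|y\|\le2$, and $\|\sigma_p(f_{d,x})\|<\varepsilon/6$ by \eqref{poly}
because $\sigma_p(\widehat d\,\widehat x)=0$. Using \eqref{poly} once more,
\[
\|\pi(dx)\xi\|<\frac{\varepsilon}{6}+\frac{\varepsilon}{2}
+\frac{2\varepsilon}{6}=\varepsilon .
\]
The vector $\xi$ induces $\varphi$ on $A$, so Lemma~\ref{vector} applies.
\end{proof}

\begin{cor}[cf.\ \cite{OAI2}]\label{groups}
Let $\Gamma$ be a group, and let $w_1,\dots,w_r$ be elements of the free
product $\Gamma*\mathbb F_n$ with linearly independent exponent vectors. Then
$\Gamma$ embeds in the quotient of $\Gamma*\mathbb F_n$ by the normal
subgroup generated by $w_1,\dots,w_r$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} with $A=C^*_r(\Gamma)$ and $k=0$. It gives a
homomorphism from $\Gamma*\mathbb F_n$ into a unitary group that is injective
on $\Gamma$ and maps each $w_i$ to $1$.
\end{proof}

\noindent
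The case $n=0$ of Theorem~\ref{main} is Brouwer's theorem for a cube. Here is
the version for a ball. Let $\mathcal C$ denote the universal unital
$C^*$-algebra generated by a contraction $z$.

\begin{cor}\label{brouwer}
Let $A$ be a unital $C^*$-algebra and let $\theta$ be a contraction in
$A*\mathcal C$. Then the closed two-sided ideal generated by $z-\theta$ has
zero intersection with $A$.
\end{cor}

\begin{proof}
Take $n=0$ and $k=2$, and put $x=h_1+ih_2$. Let
$\rho\colon A*\mathcal C\to\Auh$ be the identity on $A$ and send $z$ to the
contraction $xf(|x|)$, where $f(s)=1/\max\{1,s\}$. Let $\theta_1$ and
$\theta_2$ be the real and imaginary parts of $\rho(\theta)$, and let $\pi$
solve the resulting system. Then $\pi(x)=\pi\rho(\theta)$ is a contraction,
so $\pi\rho(z)=\pi(x)$. Thus $\pi\rho$ annihilates $z-\theta$, and it is
injective on $A$.
\end{proof}

\noindent
For operators on Hilbert space no enlargement is needed, if one is content
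with approximate solutions.

\begin{cor}
Let $H$ be a separable Hilbert space, and let $A\subseteq B(H)$ be a separable
$C^*$-algebra that contains the identity and no non-zero compact operator. Let
$w_1,\dots,w_r$ be words in unitaries from $A$ and in
$u_1^{\pm1},\dots,u_n^{\pm1}$, with linearly independent exponent vectors.
Then for each $\varepsilon>0$ there are unitaries $V_1,\dots,V_n$ on $H$ with
$\|w_i(V_1,\dots,V_n)-1\|<\varepsilon$ for all $i$.
\end{cor}

\begin{proof}
By Theorem~\ref{main} there is an exact solution in a separable $C^*$-algebra
$B\supseteq A$. Represent $B$ faithfully, unitally, and with infinite
multiplicity on a separable Hilbert space. Voiculescu's theorem, \cite{Voi},
says that any two faithful unital representations of $A$ on separable Hilbert
spaces, whose images contain no non-zero compact operator, are approximately
unitarily equivalent. Use this to transport the solution to $H$.
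\end{proof}

\begin{rem}
It is the degree that makes Theorem~\ref{main} true, and not merely the
existence of matrix solutions. For every square matrix $a$, the equation
$u^*a=a^*u$ has a unitary solution. If $a$ is a non-unitary isometry, then it
has no solution in any larger $C^*$-algebra, since $u^*a$ would be a
self-adjoint isometry and hence unitary.
\end{rem}

\section{Full elements in properly infinite $C^*$-algebras}
\noindent
An element, or a tuple of elements, of a unital $C^*$-algebra $B$ is
\emph{full} if it is contained in no proper closed two-sided ideal. Unital
$^*$-homomorphisms map full tuples to full tuples. The algebra $B$ is
\emph{properly infinite} if it contains two isometries with orthogonal
ranges; it then contains any finite number of them. Following Brown and
Pedersen, \cite{BP}, $B$ has real rank less than $k$ if the self-adjoint
$k$-tuples $(x_1,\dots,x_k)$ with $\sum x_j^2$ invertible are dense among all
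self-adjoint $k$-tuples. Such tuples are full.

We first record what exactness gives. The idea of the proof is taken from
\cite{OAI}.

\begin{prop}\label{exact}
The full elements are dense in every exact, unital, properly infinite
$C^*$-algebra $B$.
\end{prop}

\begin{proof}
Let $x\in B$ and $\varepsilon>0$. The algebra $\mathcal C$ is residually
finite dimensional and not exact (see \cite{CS}), and exactness passes to
subalgebras and quotients (see \cite{BO}). Suppose that for every contraction
$T$, in every matrix algebra $M_l$, there were a unital $^*$-homomorphism
$C^*(1,x)\to M_l$ with $x\mapsto\varepsilon T$. The product of these maps
would have image isomorphic to $\mathcal C$, which is impossible. Fix a
contraction $T$ in some $M_l$ for which there is no such map.

Take isometries $s_1,\dots,s_l$ in $B$ with orthogonal ranges, and define
$\beta\colon M_l\to B$ by $\beta(e_{ij})=s_is_j^*$. We show that
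$x-\varepsilon\beta(T)$ is full. Otherwise
$\rho(x)=\varepsilon\rho\beta(T)$ for some non-zero quotient map $\rho$. The
projection $\rho\beta(1)$ is non-zero and commutes with $\rho(x)$. Cutting
down by it gives a unital $^*$-homomorphism from $C^*(1,x)$ into
$\rho\beta(M_l)\cong M_l$ with $x\mapsto\varepsilon T$, contrary to the choice
of $T$.
\end{proof}

\begin{thm}\label{full}
Let $A$ be a unital, properly infinite $C^*$-algebra, and put
$B=A*C([-1,1])$. For every $k\ge1$ there are self-adjoint contractions
$b_1,\dots,b_k$ in $B$ such that no self-adjoint tuple $(x_1,\dots,x_k)$ with
$\max_j\|x_j-b_j\|\le1$ is full. In particular, the full elements are not
dense in $B$, and $B$ has infinite real rank.
\end{thm}

\begin{proof}
Let $h$ be the generator of $C([-1,1])$, take isometries $s_1,\dots,s_k$ in
$A$ with orthogonal ranges, and put $b_j=s_j^*hs_j$. With $n=0$, let
$\rho\colon B\to\Auh$ be the identity on $A$ and send $h$ to the self-adjoint
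contraction $\sum_j s_jh_js_j^*$. Then $\rho(b_j)=h_j$.

Given $x_1,\dots,x_k$ as in the statement, the elements
$\theta_j=\rho(b_j-x_j)$ are self-adjoint contractions. By Theorem~\ref{main}
there is a unital $^*$-homomorphism $\pi$, injective on $A$, with
$\pi(h_j)=\pi(\theta_j)$ for all $j$. This says that $\pi\rho(x_j)=0$ for all
$j$, so the tuple is not full. It follows that $B$ has real rank at least $k$.

Finally, an element generates the same ideal as its real and imaginary parts.
Taking $k=2$, we see that no element within distance $1$ of $b_1+ib_2$ is
full.
\end{proof}

\noindent
With $A=\cO_2$ the algebra $B$ is separable and is isomorphic to $M_l(B)$ for
every $l$. So its real rank is not lowered by passing to matrix algebras.

Recall from \cite{KR} that a $C^*$-algebra is \emph{weakly purely infinite} if
there is $l$ such that the direct sum of $l$ copies of any non-zero positive
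element is properly infinite; it is \emph{purely infinite} if one can take
$l=1$. The algebras in Theorem~\ref{full} are not weakly purely infinite,
because they have representations in which $h$ is a projection of rank one.
The theorem shows that any extension of Proposition~\ref{exact} to non-exact
algebras must use more than the proper infiniteness of the unit. It leaves the
following unanswered.

\begin{question}
Are the full elements dense in every unital $C^*$-algebra that is both
properly infinite and weakly purely infinite?
\end{question}

\begin{thebibliography}{99}

\bibitem{BP} L. G. Brown and G. K. Pedersen, \emph{$C^*$-algebras of real rank
zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and
finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88,
Amer. Math. Soc., 2008.

\bibitem{Choi} M.-D. Choi, \emph{The full $C^*$-algebra of the free group on
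two generators}, Pacific J. Math. \textbf{87} (1980), 41--48.

\bibitem{CS} K. Courtney and D. Sherman, \emph{The universal $C^*$-algebra of
a contraction}, J. Operator Theory \textbf{84} (2020), 153--184.

\bibitem{GR} M. Gerstenhaber and O. S. Rothaus, \emph{The solution of sets of
equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962),
1531--1533.

\bibitem{Hir} M. W. Hirsch, \emph{Differential topology}, Graduate Texts in
Mathematics, vol.~33, Springer, 1976.

\bibitem{How} J. Howie, \emph{On pairs of 2-complexes and systems of equations
over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

\bibitem{Kak} S. Kakutani, \emph{Topological properties of the unit sphere of
a Hilbert space}, Proc. Imp. Acad. Tokyo \textbf{19} (1943), 269--271.

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Infinite non-simple
$C^*$-algebras: absorbing the Cuntz algebra $\cO_\infty$}, Adv. Math.
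\textbf{167} (2002), 195--264.

\bibitem{LS} P. K. Lin and Y. Sternfeld, \emph{Convex sets with the Lipschitz
fixed point property are compact}, Proc. Amer. Math. Soc. \textbf{93} (1985),
633--639.

\bibitem{OAI} OpenAI, \emph{Weak pure infiniteness and $\cO_\infty$
absorption}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI, collection of mathematical preprints, 2026,
\texttt{github.com/openai/math}.

\bibitem{PR} F. Perera and M. R\o rdam, \emph{AF-embeddings into
$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{217} (2004),
142--170.

\bibitem{Pes} V. G. Pestov, \emph{Hyperlinear and sofic groups: a brief
guide}, Bull. Symbolic Logic \textbf{14} (2008), 449--480.

\bibitem{KT} A. Klyachko and A. Thom, \emph{New topological methods to solve
equations over groups}, Algebr. Geom. Topol. \textbf{17} (2017), 331--353.

\bibitem{Ror} M. R\o rdam, \emph{A simple $C^*$-algebra with a finite and an
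infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

\bibitem{Vil} J. Villadsen, \emph{On the stable rank of simple
$C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\bibitem{Voi} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann
theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\end{thebibliography}

\end{document}
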